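\documentclass[a4paper,leqno]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\be}{\mathbb E}
\newcommand{\bn}{\mathbb N}
\newcommand{\br}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vare}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{thm}{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
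\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Large closed ideals of operators on $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47L20, 46E30, 47B38}

\begin{abstract}
  A closed ideal of $\cL(L_1)$ is large if it contains an operator that
  is not strictly singular. Johnson, Pisier and Schechtman asked whether
  there are more than three proper large closed ideals, and a fourth was
  recently found by Nasseri. We show that there are $2^\fc$. In fact,
  $2^\fc$ closed ideals lie between the ideal of representable operators
  and any strictly bigger closed ideal, and the same holds for the ideal
  of Dunford--Pettis operators. The proof adapts a construction of
  Freeman, Schlumprecht and Zs\'ak, with tensor products of expanders in
  place of direct sums of matrices with the Restricted Isometry Property.
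\end{abstract}

\maketitle

\section{Introduction}

By classical theorems of Calkin~\cite{calkin} and of Gohberg, Markus and
Feldman~\cite{gmf}, the algebra $\cL(\ell_p)$, $1\leq p<\infty$, has just
one non-zero proper closed ideal. Pietsch's questions~\cite{pietsch}
about the other classical spaces began to be answered only much later.
Schlumprecht and Zs\'ak~\cite{sz} found continuum many closed ideals in
$\cL(\ell_p\oplus\ell_q)$ for $1<p<q<\infty$. Freeman, Schlumprecht and
Zs\'ak~\cite{fsz} did the same for $\cL(\ell_p\oplus\mathrm{c}_0)$ and
related algebras by means of matrices with the Restricted Isometry
Property (RIP). Johnson and Schechtman~\cite{js} then showed that
$\cL(L_p)$, $1<p\neq2<\infty$, has $2^\fc$ closed ideals, and further
spaces with this property were given in~\cite{fsz2}.

This paper is about $L_1=L_1[0,1]$. The classical closed ideals of
$\cL(L_1)$ form a chain
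\[
\{0\}\subsetneq\cK\subsetneq\cS\subsetneq\cG\subsetneq\cD\subsetneq\cM
\subsetneq\cL(L_1)\ .
\]
Here $\cK$ and $\cS$ are the compact and the strictly singular
operators. The ideal $\cG$ consists of the representable operators, which
are the same as those factoring through $\ell_1$~\cite{ls}. The ideal
$\cD$ consists of the Dunford--Pettis operators, and $\cM$ is the unique
maximal ideal, identified by Enflo and Starbird~\cite{es}. An ideal is
called \emph{small} if it is contained in $\cS$, and \emph{large}
otherwise. Every large ideal contains $\cG$. All of this is explained in
the introduction of~\cite{jps}.

In that paper Johnson, Pisier and Schechtman constructed a continuum of
small closed ideals in $\cL(L_1)$. They asked whether there is any proper
large closed ideal besides $\cG$, $\cD$ and $\cM$, and pointed out the
connection with the problem of describing the complemented subspaces of
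$L_1$. Very recently Nasseri~\cite{nasseri} produced a fourth one. His
paper leaves open whether there are infinitely many, and four is the best
lower bound that we have found in the literature. Our first result
determines the number of large closed ideals. It also shows that all of
them except $\cG$ have as many large closed subideals as possible.

\begin{mainthm}
  \label{main:G}
  Let $\cJ$ be a closed ideal of $\cL(L_1)$ that properly contains
  $\cG$. Then there are $2^\fc$ closed ideals between $\cG$ and
  $\cJ\cap\cD$. In particular, $\cL(L_1)$ has exactly $2^\fc$ large
  closed ideals.
\end{mainthm}

The upper bound is clear, as $\cL(L_1)$ has cardinality $\fc$. The plan
for the lower bound comes from~\cite{fsz}. There, finite matrices of
rapidly growing sizes are assembled into operators indexed by infinite
sets $M\subset\bn$, and the presence of the $m^{\text{th}}$ matrix is
detected by a functional that averages over a large family of vectors.
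Earlier matrices escape this functional because their rank is too small.
Later ones escape it because of a Bessel inequality, which is supplied by
the RIP.

Two changes are needed for large ideals. Firstly, a block-diagonal
operator on $L_1$ with blocks of finite rank belongs to $\cG$. We
therefore use infinite tensor products instead of direct sums. The
factors are random walks on expander graphs. Expanders are known in
Compressed Sensing as an $\ell_1$ counterpart of RIP
matrices~\cite{bgiks}, and their spectral gap will be our Bessel
inequality. Secondly, this inequality lives in $L_2$, whereas an ideal
allows composition with arbitrary operators on $L_1$. Here we use the
fact that the averaging functionals are continuous for a norm much weaker
than the operator norm. In that norm the outer factors can be replaced by
operators that are bounded on every $L_p$.

Combining this method with hypercontractivity, we obtain the same
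conclusion one step higher in the chain.

\begin{mainthm}
  \label{main:D}
  Let $\cJ$ be a closed ideal of $\cL(L_1)$ that properly contains
  $\cD$. Then there are $2^\fc$ closed ideals between $\cD$ and $\cJ$.
  In particular, there are $2^\fc$ closed ideals between $\cD$ and $\cM$.
\end{mainthm}

Thus neither $\cL(L_1)/\cG$ nor $\cL(L_1)/\cD$ has a minimal non-zero
closed ideal. By contrast, $\cG/\cS$ is the smallest non-zero closed
ideal of $\cL(L_1)/\cS$.

Section~\ref{sec:G} introduces the functionals and the operators, and
proves Theorem~\ref{main:G}. Theorem~\ref{main:D} is proved in
Section~\ref{sec:D}. In Section~\ref{sec:further} we exhibit two natural
chains of large ideals, coming from biased coins and from Schatten
classes, and we state some problems.

Scalars are real. We write $\ip fg=\int fg$, and $p'$ is the conjugate
index of $p$. For $S\in\cL(L_1)$ we denote by $\norm{S}_{p\to q}$ the
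norm, possibly infinite, of $S$ as a map from $L_p$ to $L_q$. The closed
ideal generated by $S$ is $\cJ^S$, and $\cI\vee\cJ$ is the closure of
$\cI+\cJ$.

\section{Closed ideals above the representable operators}
\label{sec:G}

We work on the group $\Omega=\{-1,1\}^\bn$ with its Haar probability
measure $\mu$, and from now on $L_p=L_p(\mu)$. A \emph{cylinder function}
on $\Omega$ or on $\Omega\times\Omega$ is a function of finitely many
coordinates, and a \emph{cylinder set} is a set whose indicator is such a
function. We let $P_k$ be the conditional expectation onto the first $k$
coordinates, so that $P_0f=(\int f)\one$. A \emph{Markov operator} is a
positive operator on $L_1$ that fixes $\one$ and preserves integrals. It
is a contraction on every $L_p$. We shall use the standard fact that
every operator on $L_1$ is a difference of two positive ones.

Recall that $S\in\cL(L_1)$ is \emph{representable} if
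$Sf=\int f(x)\kappa(x)\,d\mu(x)$ for some bounded measurable
$\kappa\colon\Omega\to L_1$. It is \emph{Dunford--Pettis} if it maps
weakly null sequences to norm null sequences.

We first define the functionals. Let $h(x,y)$ be a cylinder function on
$\Omega\times\Omega$ that depends on $x$ through $l$ coordinates. These
coordinates divide $\Omega$ into $v=2^l$ atoms $U_1,\dots,U_v$. Put
$e_i=v\one_{U_i}$, let $h_i=h(x,\cdot)$ for $x\in U_i$, and set
\[
\Phi_h(S)=\frac1v\sum_{i=1}^v\ip{Se_i}{h_i}\qquad(S\in\cL(L_1))\ .
\]
This does not change if the set of coordinates is enlarged. It is linear
in $h$, and $\Phi_{f\otimes g}(S)=\ip{Sf}g$. Since $\norm{e_i}_1=1$ and
$\norm{e_i}_2=2^{l/2}$, we have
\begin{equation}
  \label{eq:bounds}
  \abs{\Phi_h(S)}\leq\norm h_\infty\norm S\qquad\text{and}\qquad
  \abs{\Phi_h(S)}\leq2^{l/2}\norm h_\infty\norm S_{2\to2}\ .
\end{equation}
By the first inequality and the Riesz representation theorem, there is a
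unique finite signed measure $\nu_S$ on $\Omega\times\Omega$ with
$\Phi_h(S)=\int h\,d\nu_S$ for all cylinder functions $h$. This is a form
of the well known representation of operators on $L_1$ by measures
(see~\cite{kalton}). We need three of its properties.
\begin{itemize}
\item[(a)] If $S$ is positive, then $\nu_S$ is a positive measure of
  total mass $\norm{S\one}_1$.
\item[(b)] If $D\in\cL(L_1)$ maps cylinder functions to cylinder
  functions, then $\Phi_h(SD)=\int D^{(1)}h\,d\nu_S$. Here $D^{(1)}h$ is
  the result of applying $D$ to $h$ in the first variable.
\item[(c)] $S$ is representable if and only if $\nu_S\ll\mu\otimes\mu$.
\end{itemize}
Property~(a) is immediate, and~(b) is checked on products $f\otimes g$.
For~(c), identify $L_1(\mu\otimes\mu)$ with $L_1(\mu;L_1)$. Then $\nu_S$
has density $\kappa$ exactly when $S\one_U=\int_U\kappa\,d\mu$ for all
Borel sets $U$, and this forces $\norm{\kappa(x)}_1\leq\norm S$ almost
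everywhere.

We next describe the matrices. For every $\vare>0$ there is a
$\delta(\vare)\in(0,1]$ with the following property. For every even
$k\geq2$ there is a symmetric stochastic matrix $w$, indexed by
$\{-1,1\}^k$, such that
\begin{equation}
  \label{eq:sparse}
  \text{every non-zero entry of $w$ is at least $\delta(\vare)$,}
\end{equation}
\begin{equation}
  \label{eq:bessel}
  \norm{wf}_2\leq\vare\norm f_2\qquad
  \text{for every $f$ on $\{-1,1\}^k$ with mean zero.}
\end{equation}
We call such a matrix an \emph{$\vare$-expander}. To obtain one, recall
the theorem of Margulis and Gabber--Galil~\cite[Section~8]{hlw}: there is
a constant $\lambda<1$ such that for every $n$ there is an $8$-regular
multigraph on $n^2$ vertices whose normalized adjacency matrix has norm
at most $\lambda$ on the vectors of mean zero. Take $n=2^{k/2}$, raise
this matrix to a power $s\geq1$ with $\lambda^s\leq\vare$, and put
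$\delta(\vare)=8^{-s}$. Note that~\eqref{eq:bessel} is a Bessel
inequality for the rows of $w$. It is essential that $\delta(\vare)$ does
not depend on $k$.

Suppose now that a sequence $(c_k)$ of non-negative numbers tending to
zero is given. Put $k_0=0$. Once $k_{n-1}$ is defined, set
\begin{equation}
  \label{eq:eps}
  \vare_n=\frac{2^{-k_{n-1}}}n\ ,\qquad
  \gamma_n=\delta(\vare_1)\delta(\vare_2)\cdots\delta(\vare_n)\ ,
\end{equation}
and choose an even integer $k_n>k_{n-1}$ with
\begin{equation}
  \label{eq:k}
  c_{k_n}\leq\gamma_n\vare_n\ .
\end{equation}
Let $M=\{m_1<m_2<\dots\}$ be an infinite subset of $\bn$, and put
$m_0=0$. For each $j$ fix an $\vare_{m_j}$-expander $w_j$ on the block of
coordinates $(k_{m_{j-1}},k_{m_j}]$. We define
\[
W_M=w_1\otimes w_2\otimes w_3\otimes\cdots\ .
\]
That is, $W_M$ is the Markov operator that acts as
$w_1\otimes\dots\otimes w_j$ on functions of the first $k_{m_j}$
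coordinates. By~\eqref{eq:sparse}, for each $m\in M$ it acts on functions
of the first $k_m$ coordinates by a symmetric stochastic matrix whose
non-zero entries are at least $\gamma_m$. We can now state the separation
theorem behind Theorem~\ref{main:G}.

\begin{thm}
  \label{thm:separate-G}
  Let $\cJ$ be a closed ideal that properly contains $\cG$. Then one can
  choose $T\in\cJ$ and the sequence $(c_k)$ so that the following holds.
  For every infinite $M\subset\bn$ there is a $\Phi\in\cL(L_1)^*$ such
  that
  \begin{itemize}
  \item[(i)] $\Phi(TW_M)\neq0$, and
  \item[(ii)] $\Phi$ vanishes on $\cG$, and on $\cJ^{W_N}$ for every
    infinite $N\subset\bn$ with $M\cap N$ finite.
  \end{itemize}
\end{thm}

To count ideals we use an almost disjoint family, as in~\cite{js}
and~\cite{fsz2}. Fix a family $\cC$ of continuum many infinite subsets of
$\bn$, any two of which have finite intersection. With $\cJ$, $T$ and
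$W_M$ as in Theorem~\ref{thm:separate-G}, and for $\cA\subset\cC$, let
$\varphi(\cA)$ be the closed ideal generated by
$\cG\cup\{TW_M:M\in\cA\}$.

\begin{thm}
  \label{thm:structure}
  We have $\cG\subset\varphi(\cA)\subset\cJ\cap\cD$ for all
  $\cA\subset\cC$. Moreover, $\varphi(\cA)\subset\varphi(\cB)$ if and
  only if $\cA\subset\cB$.
\end{thm}

Theorem~\ref{main:G} follows at once. Before giving the proofs, let us
describe the idea. If $T$ is not representable, then $\nu_T$ charges a
$\mu\otimes\mu$-null set. Seen through the first $k_m$ coordinates, this
set has tiny measure. For $m\in M$, composition with $W_M$ enlarges it by
a factor of at most $1/\gamma_m$, so it stays tiny, and its indicator
gives a functional that detects $TW_M$. Now let $m\notin N$. The factors
of $W_N$ with index below $m$ give a kernel bounded by $2^{k_{m-1}}$,
which cannot put much mass on so small a set. The factors with index
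above $m$ are so close to averaging operators that a test involving only
$k_m$ coordinates cannot see the difference.

The first lemma lets us compose these estimates with arbitrary operators
on $L_1$. A similar truncation occurs in~\cite{jps}. Note that the error
need not be small in operator norm.

\begin{lem}
  \label{lem:truncate}
  Let $A,D,B$ be positive operators on $L_1$ and let $\eta>0$. Then there
  are positive operators $A',B'$ and a constant $C$ such that
  $\norm{A'}_{p\to p}\leq C$ and $\norm{B'}_{p\to p}\leq C$ for all
  $1\leq p\leq\infty$, and
  \[
  \abs{\Phi_h(ADB)-\Phi_h(A'DB')}\leq\eta\norm h_\infty
  \]
  for all cylinder functions $h$.
\end{lem}

\begin{proof}
  Define $A_jf=\one_{\{A\one\leq j\}}Af$ and
  $B_jf=\one_{\{B\one\leq j\}}Bf$. These positive operators have norm at
  most $j$ on $L_\infty$. By interpolation, their norms on every $L_p$
  are at most $\max\{j,\norm A,\norm B\}$. The operator
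  \[
  S_j=ADB-A_jDB_j=(A-A_j)DB+A_jD(B-B_j)
  \]
  is positive, so $\abs{\Phi_h(S_j)}\leq\norm h_\infty\norm{S_j\one}_1$
  by~(a). Since $A_j\to A$ and $B_j\to B$ strongly on $L_1$, we have
  $\norm{S_j\one}_1\to0$. Take $A'=A_j$ and $B'=B_j$ for a large $j$.
\end{proof}

We need a way to measure how small a subset of $\Omega\times\Omega$ is.
For a cylinder set $K$ and $1\leq p<2$, put
\[
\capa_p(K)=\sup\big\{\nu_S(K):\,S\in\cL(L_1)\text{ positive},\
\norm S_{p\to p'}\leq1\big\}\ .
\]
If $\norm S_{1\to\infty}\leq1$, then $\nu_S(U\times V)\leq\mu(U)\mu(V)$
for all cylinder sets $U,V$, with equality for $S=P_0$. Hence
$\capa_1(K)=(\mu\otimes\mu)(K)$. The case $p>1$ will be used in the next
section.

\begin{lem}
  \label{lem:vanish}
  Let $1\leq p<2$, and let $D$ be a positive operator on $L_1$. Let $m$
  range over an infinite subset of $\bn$. For each $m$ let $h_m$ be a
  cylinder function with $\abs{h_m}\leq1$ that depends on $x$ through
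  $l_m$ coordinates and vanishes outside a cylinder set $H_m$. Assume
  that there are positive operators $V_m$ with
  \[
  2^{l_m/2}\norm{D-V_m}_{2\to2}\to0\qquad\text{and}\qquad
  \norm{V_m}_{p\to p'}\capa_p(H_m)\to0\ .
  \]
  Then $\Phi_{h_m}(S)\to0$ for every $S\in\cJ^D$.
\end{lem}

\begin{proof}
  The functionals $\Phi_{h_m}$ have norm at most one, so it is enough to
  treat $S=ADB$ with $A$ and $B$ positive. Given $\eta>0$, take $A'$,
  $B'$ and $C$ from Lemma~\ref{lem:truncate}. By~\eqref{eq:bounds},
  \[
  \abs{\Phi_{h_m}(A'(D-V_m)B')}\leq C^22^{l_m/2}\norm{D-V_m}_{2\to2}\ .
  \]
  The operator $A'V_mB'$ is positive, and therefore
  \[
  \abs{\Phi_{h_m}(A'V_mB')}\leq\nu_{A'V_mB'}(H_m)
  \leq C^2\norm{V_m}_{p\to p'}\capa_p(H_m)\ .
  \]
  As $C$ does not depend on $m$, both bounds tend to zero. Thus
  $\limsup_m\abs{\Phi_{h_m}(ADB)}\leq\eta$.
\end{proof}

The next two lemmas describe our operators at an index that is absent
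and at an index that is present.

\begin{lem}
  \label{lem:absent}
  Let $N\subset\bn$ be infinite. Then $W_N\in\cD$, and for each
  $m\in\bn\setminus N$ there is an operator $V_m$ with
  \[
  0\leq V_m\leq2^{k_{m-1}}P_0\qquad\text{and}\qquad
  \norm{W_N-V_m}_{2\to2}\leq\vare_{m+1}\ .
  \]
\end{lem}

\begin{proof}
  Write $N=\{n_1<n_2<\dots\}$ and $n_0=0$. For a finite set
  $G\subset\bn$, let $X_G$ be the span of the products
  $\prod_{i\in G}f_i$, where $f_i$ is a function of mean zero on the
  $i^{\text{th}}$ block of $W_N$. Then $L_2$ is the orthogonal sum of the
  spaces $X_G$. Each $X_G$ is invariant under $W_N$, and
  by~\eqref{eq:bessel} the restriction has norm at most
  $\prod_{i\in G}\vare_{n_i}$. Fix $j\geq1$ and put $l=k_{n_{j-1}}$. The
  kernel of $P_l$ in $L_2$ is the sum of those $X_G$ for which $G$
  contains some $i\geq j$. Since $1=\vare_1>\vare_2>\dots$, we obtain
  \begin{equation}
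    \label{eq:tail}
    \norm{W_N-W_NP_l}_{2\to2}\leq\vare_{n_j}\ .
  \end{equation}
  Hence $W_N$ is compact on $L_2$. A weakly null sequence in $L_1$ is
  uniformly integrable, so it lies arbitrarily close to a bounded subset
  of $L_2$. Its image under $W_N$ is therefore relatively compact in
  $L_1$, which shows that $W_N\in\cD$.

  If $m\notin N$, choose $j$ with $n_{j-1}<m<n_j$, and put $V_m=W_NP_l$
  with $l$ as above. Then~\eqref{eq:tail} gives the norm estimate. Also
  $l\leq k_{m-1}$, $P_l\leq2^lP_0$ and $W_NP_0=P_0$, so
  $0\leq V_m\leq2^{k_{m-1}}P_0$.
\end{proof}

\begin{lem}
  \label{lem:present}
  Let $F\subset\bn$ be finite, and let $w$ be a symmetric stochastic
  matrix on $\{-1,1\}^F$ whose non-zero entries are at least $\gamma>0$.
  Let $W$ be the Markov operator that applies $w$ to the coordinates in
  $F$ and leaves the others alone. Let $K\subset\Omega\times\Omega$
  depend only on the coordinates of $x$ and $y$ in $F$. Then there is a
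  set $H$, depending only on these coordinates, such that
  \[
  W^{(1)}\one_H=1\text{ on }K\qquad\text{and}\qquad
  \capa_p(H)\leq\gamma^{-1}\capa_p(K)\quad(1\leq p<2)\ .
  \]
\end{lem}

\begin{proof}
  Regard $K$ as a subset of $\{-1,1\}^F\times\{-1,1\}^F$, and let $H$
  consist of all $(x',y)$ such that $w(x',x)>0$ for some $x$ with
  $(x,y)\in K$. The first assertion holds because $w$ is symmetric and
  stochastic. Next, $\gamma\one_H\leq W^{(1)}\one_K$. If $S$ is positive
  with $\norm S_{p\to p'}\leq1$, then $SW$ has the same two properties,
  and~(b) yields $\gamma\nu_S(H)\leq\nu_{SW}(K)\leq\capa_p(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separate-G}]
  Take $T\in\cJ\setminus\cG$, and let $\nu_T=\nu_a+\nu_s$ be the Lebesgue
  decomposition with respect to $\mu\otimes\mu$. By~(c) the singular part
  $\nu_s$ is not zero, so $\nu_s(U\times V)\neq0$ for some cylinder sets
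  $U$ and $V$. The operator $f\mapsto\one_VT(\one_Uf)$ belongs to $\cJ$,
  and its measure is the restriction of $\nu_T$ to $U\times V$. Replacing
  $T$ by a multiple of this operator, we may assume that
  $\nu_s(\Omega\times\Omega)=1$.

  By regularity there is a compact set $K$ with $(\mu\otimes\mu)(K)=0$
  whose complement has $\abs{\nu_s}$-measure at most $\frac12$. Let $K_k$
  be the set of pairs that agree with some pair from $K$ in the first $k$
  coordinates of both variables. These cylinder sets decrease to $K$.
  Hence the numbers $c_k=(\mu\otimes\mu)(K_k)$ tend to zero, and we use
  them in~\eqref{eq:k}.

  Fix an infinite set $M$. For $m\in M$ apply Lemma~\ref{lem:present} to
  $K_{k_m}$ and to the matrix by which $W_M$ acts on the first $k_m$
  coordinates. We obtain a set $H_m$ depending on these coordinates,
  which by~\eqref{eq:k} satisfies
  \begin{equation}
    \label{eq:small}
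    \capa_1(H_m)=(\mu\otimes\mu)(H_m)\leq c_{k_m}/\gamma_m\leq\vare_m\ .
  \end{equation}
  Put $h_m=\one_{H_m}$ and $u_m=W_M^{(1)}h_m$. Then $0\leq u_m\leq1$, and
  $u_m=1$ on $K$. Let $\Phi$ be a weak$^*$ cluster point of the sequence
  $(\Phi_{h_m})_{m\in M}$.

  By~(b) we have
  \[
  \Phi_{h_m}(TW_M)=\int u_m\,d\nu_a+1-\int(1-u_m)\,d\nu_s\ .
  \]
  The first integral tends to zero, because $0\leq u_m\leq1$ and
  $\int u_m\,d(\mu\otimes\mu)=(\mu\otimes\mu)(H_m)\to0$. The last one is
  at most $\frac12$ in absolute value by the choice of $K$. Thus
  $\Phi(TW_M)\geq\frac12$, which is~(i).

  If $S\in\cG$, then $\Phi_{h_m}(S)=\nu_S(H_m)\to0$ by~(c)
  and~\eqref{eq:small}. Finally, let $N$ be infinite with $M\cap N$
  finite. For all large $m\in M$ we have $m\notin N$, and
  Lemma~\ref{lem:absent} provides $V_m$. By~\eqref{eq:eps}
  and~\eqref{eq:small},
  \begin{gather*}
    2^{k_m/2}\norm{W_N-V_m}_{2\to2}\leq2^{k_m/2}\vare_{m+1}\leq\frac1m\ ,\\
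    \norm{V_m}_{1\to\infty}\capa_1(H_m)\leq2^{k_{m-1}}\vare_m=\frac1m\ .
  \end{gather*}
  Lemma~\ref{lem:vanish} with $p=1$ shows that $\Phi$ vanishes on
  $\cJ^{W_N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
  Each $TW_M$ lies in $\cJ$, and also in $\cD$ by
  Lemma~\ref{lem:absent}. This gives the first assertion. The map
  $\varphi$ is clearly monotone. Suppose that $M\in\cA\setminus\cB$, and
  take the functional $\Phi$ given for $M$ by
  Theorem~\ref{thm:separate-G}. The ideal $\varphi(\cB)$ is contained in
  the closed linear span of $\cG$ and the ideals $\cJ^{W_N}$, $N\in\cB$,
  so $\Phi$ vanishes on it. Hence
  $TW_M\in\varphi(\cA)\setminus\varphi(\cB)$.
\end{proof}

\begin{rem}
  Kaufman, Petrakis, Riddle and Uhl~\cite{kpru}, following work of
  Bourgain~\cite{bourgain}, proved that for every $T\in\cL(L_1)\setminus\cG$
  there is a $D\in\cD$ with $TD\notin\cG$. So the inequality
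  $\cJ\cap\cD\neq\cG$ in Theorem~\ref{main:G} is due to them. What
  Theorem~\ref{thm:separate-G} adds is a continuum of such products, none
  of which lies in the closed ideal generated by the others.
\end{rem}

\section{Closed ideals above the Dunford--Pettis operators}
\label{sec:D}

The operators $W_M$ belong to $\cD$, so they cannot be used as they stand
to prove Theorem~\ref{main:D}. We shall tensor them with convolution by a
biased coin, an operator studied on $L_1$ by Rosenthal~\cite{rosenthal}.
For $0<\sigma\leq1$, let $\xi=(\xi_n)$ be a sequence of independent
random signs of mean $\sigma$, and define the Markov operator
\[
C_\sigma f(x)=\be f(\xi_1x_1,\xi_2x_2,\dots)\ .
\]
Bonami's inequality~\cite{bonami} states that
$\norm{C_\sigma}_{p\to q}\leq1$ whenever $1<p\leq q<\infty$ and
$\sigma^2\leq(p-1)/(q-1)$. In particular,
\begin{equation}
  \label{eq:bonami}
  \norm{C_\sigma}_{p\to p'}\leq1\qquad\text{for }p=1+\sigma\ .
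\end{equation}
The following result contains Theorem~\ref{main:D}.

\begin{thm}
  \label{thm:separate-D}
  Let $\cJ$ be a closed ideal that is not contained in $\cD$. Then there
  exist $T\in\cJ$ and Markov operators $D_M$, indexed by the infinite
  subsets of $\bn$, with the following property. For every infinite $M$
  there is a $\Phi\in\cL(L_1)^*$ such that
  \begin{itemize}
  \item[(i)] $\Phi(TD_M)\neq0$, and
  \item[(ii)] $\Phi$ vanishes on $\cD$, and on $\cJ^{D_N}$ for every
    infinite $N\subset\bn$ with $M\cap N$ finite.
  \end{itemize}
  Consequently, the power set of $\cC$ embeds, as an ordered set, into
  the set of closed ideals between $\cD$ and $\cD\vee\cJ$.
\end{thm}

We write $r_n(x)=x_n$ for the Rademacher functions. For a non-empty
finite set $F\subset\bn$ we put
\[
z_F(x,y)=\frac1{\abs F}\sum_{n\in F}x_ny_n\ .
\]
The proof rests on three lemmas, which describe these empirical
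correlations for three kinds of operators. The first is a standard
argument with martingale differences and Riesz products.

\begin{lem}
  \label{lem:rademacher}
  If $T\notin\cD$, then there are $A,B\in\cL(L_1)$ with
  $\ip{ATBr_n}{r_n}\geq1$ for all $n\in\bn$.
\end{lem}

\begin{proof}
  Choose a weakly null sequence $(f_n)$ with $\norm{Tf_n}_1\geq1$. By
  uniform integrability there are a constant $C$ and cylinder functions
  $g_n$ with $\abs{g_n}\leq C$ and
  $\norm{f_n-g_n}_1\leq(16\norm T)^{-1}$. Fix $l\geq0$ and put
  $Q=\Id-P_l$. As $P_l$ has finite rank, $\norm{QTQf_n-Tf_n}_1\to0$, and
  so $\norm{QTQg_n}_1>\frac12$ for some $n$. Choose a cylinder function
  $g$ with $\abs g\leq1$ and $\ip{QTQg_n}g>\frac12$. Then $a=Qg_n/(2C)$
  and $b=Qg/2$ are cylinder functions bounded by one, with
  $P_la=P_lb=0$ and $\ip{Ta}b\geq1/(8C)$.

  Repeating this, we obtain integers $0=l_0<l_1<\dots$ and functions
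  $a_n,b_n$ of the first $l_n$ coordinates. They are bounded by one, are
  annihilated by $P_{l_{n-1}}$, and satisfy $\ip{Ta_n}{b_n}\geq1/(8C)$.
  For a function $f$ of the first $k$ coordinates, put
  \[
  Bf(x)=\int f(t)\prod_{n=1}^k\big(1+t_na_n(x)\big)\,d\mu(t)\ .
  \]
  This is independent of the choice of $k$. The map $B$ is positive and
  sends $\prod_{n\in F}r_n$ to $\prod_{n\in F}a_n$, which has mean zero
  when $F\neq\emptyset$. So $B$ extends to a Markov operator with
  $Br_n=a_n$. In the same way we get a Markov operator $\tilde B$ with
  $\tilde Br_n=b_n$. Its adjoint extends from $L_\infty$ to a Markov
  operator $\tilde A$, and $\ip{\tilde ATBr_n}{r_n}=\ip{Ta_n}{b_n}$. It
  remains to set $A=8C\tilde A$.
\end{proof}

\begin{lem}
  \label{lem:dp}
  If $S\in\cD$, then $\int z_F^2\,d\abs{\nu_S}\to0$ as $\abs F\to\infty$.
\end{lem}

\begin{proof}
  Enumerate the products $r_nr_l$, $n<l$, as $(\chi_j)$. Let $f$ and $g$
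  be cylinder functions. The sequence $(f\chi_j)$ is weakly null in
  $L_1$, and hence
  \[
  \int(f\otimes g)(\chi_j\otimes\chi_j)\,d\nu_S
  =\ip{S(f\chi_j)}{g\chi_j}\to0\ .
  \]
  The functions $f\otimes g$ span a dense subspace of
  $L_1(\abs{\nu_S})$, and $\abs{\chi_j\otimes\chi_j}=1$. We may therefore
  replace $f\otimes g$ by the sign of $\nu_S$, and obtain
  $\int\chi_j\otimes\chi_j\,d\abs{\nu_S}\to0$. Thus, for each $\eta>0$,
  only finitely many pairs $n\neq l$ satisfy
  $\int x_ny_nx_ly_l\,d\abs{\nu_S}>\eta$. The lemma follows by expanding
  $z_F^2$.
\end{proof}

\begin{lem}
  \label{lem:capacity}
  Let $0<\sigma<\tau<1$ and $p=1+\sigma$. There is a $\beta>0$ such that
  \[
  \capa_p\big(\{\abs{z_F}\geq\tau\}\big)\leq2e^{-\beta\abs F}
  \]
  for every non-empty finite set $F\subset\bn$.
\end{lem}

\begin{proof}
  Let $k=\abs F$ and $0<t<1/(2p)$. Let $g=(g_n)_{n\in F}$ be a standard
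  Gaussian vector, and put
  $f_g(x)=\exp\big(\sqrt t\sum_{n\in F}g_nx_n\big)$. Then
  \[
  \be f_g(x)f_g(y)=\exp\Big(\frac t2\sum_{n\in F}(x_n+y_n)^2\Big)
  =\exp\big(tk(1+z_F(x,y))\big)\ .
  \]
  From $\cosh s\leq e^{s^2/2}$ we get
  $\norm{f_g}_p^2\leq\exp\big(pt\sum g_n^2\big)$, and so
  $\be\norm{f_g}_p^2\leq(1-2pt)^{-k/2}$. If $S$ is positive with
  $\norm S_{p\to p'}\leq1$, then Markov's inequality and Fubini's theorem
  give
  \[
  \nu_S(\{z_F\geq\tau\})\leq e^{-tk(1+\tau)}\,\be\ip{Sf_g}{f_g}
  \leq\Big(e^{-t(1+\tau)}(1-2pt)^{-1/2}\Big)^k\ .
  \]
  The logarithm of the expression in brackets is
  $t(\sigma-\tau)+O(t^2)$. We fix $t$ so that it is negative, and call it
  $-\beta$. The set $\{z_F\leq-\tau\}$ is treated in the same way, using
  $f_g(x)f_{-g}(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separate-D}]
  By Lemma~\ref{lem:rademacher} there is a $T\in\cJ$ whose measure
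  $\nu=\nu_T$ satisfies $\int x_ny_n\,d\nu\geq1$ for all $n$. A
  subsequence of $(x_ny_n)$ converges weakly in $L_2(\abs\nu)$ to a
  function $\theta$, and we have $\abs\theta\leq1$ and
  $\int\theta\,d\nu\geq1$. Split this subsequence into two, and apply the
  Banach--Saks theorem to each part. This gives disjoint infinite sets
  $\Lambda,\Lambda'\subset\bn$ such that
  \begin{equation}
    \label{eq:cesaro}
    z_{F_k}\to\theta\quad\text{and}\quad z_{F'_k}\to\theta\qquad
    \text{in }L_2(\abs\nu)\ ,
  \end{equation}
  where $F_k$ and $F'_k$ consist of the first $k$ elements of $\Lambda$
  and $\Lambda'$, respectively.

  Put $\sigma=1/(6\norm\nu)$, so that $\sigma\leq\frac16$, and let
  $p=1+\sigma$. Define $\psi\colon\br\to[-1,1]$ by
  \[
  \psi(t)=\operatorname{sign}(t)\min\big\{(\abs t-3\sigma)^+,1\big\}\ .
  \]
  This function is $1$-Lipschitz and vanishes on $[-3\sigma,3\sigma]$.
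  Since $\abs{\psi(t)-t}\leq3\sigma$ for $\abs t\leq1$, we have
  \begin{equation}
    \label{eq:psi}
    \int\psi(\theta)\,d\nu\geq1-3\sigma\norm\nu=\tfrac12\ .
  \end{equation}

  Let $K_k=\{\abs{z_{F_k}}\geq2\sigma\}$. By Lemma~\ref{lem:capacity} the
  numbers $c_k=\capa_p(K_k)$ tend to zero. We use them in~\eqref{eq:k} to
  define the operators $W_M$. Write
  $\Omega=\{-1,1\}^\Lambda\times\{-1,1\}^{\bn\setminus\Lambda}$, identify
  each factor with $\Omega$ by listing its coordinates in increasing
  order, and set
  \[
  D_M=W_M\otimes C_\sigma\ .
  \]
  Fix an infinite set $M$. For $m\in M$ apply Lemma~\ref{lem:present} to
  $K_{k_m}$ and to the matrix by which $W_M$ acts on the coordinates in
  $F_{k_m}$. We get a set $H_m$, depending only on these coordinates,
  with $\capa_p(H_m)\leq\vare_m$. The function
  $u_m=D_M^{(1)}\one_{H_m}$ takes values in $[0,1]$ and equals one on
  $K_{k_m}$. Write $\zeta_m=z_{F'_{k_m}}$, and define
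  \[
  h_m=\one_{H_m}\cdot\psi(\zeta_m/\sigma)\ .
  \]
  Let $\Phi$ be a weak$^*$ cluster point of $(\Phi_{h_m})_{m\in M}$.

  We first prove~(i). The two factors of $h_m$ depend on coordinates in
  $\Lambda$ and in $\bn\setminus\Lambda$, respectively. Hence
  $D_M^{(1)}h_m=u_mv_m$, where
  \[
  v_m(x,y)=\be\,\psi\Big(\frac1{\sigma k_m}
  \sum_{n\in F'_{k_m}}\xi_nx_ny_n\Big)\ .
  \]
  The argument of $\psi$ here has mean $\zeta_m(x,y)$ and variance at
  most $1/(\sigma^2k_m)$. Thus
  $\abs{v_m-\psi(\zeta_m)}\leq1/(\sigma\sqrt{k_m})$ everywhere, and
  by~\eqref{eq:cesaro} we have $v_m\to\psi(\theta)$ in $L_1(\abs\nu)$.
  Next, wherever $(1-u_m)\psi(\theta)\neq0$, we have both
  $\abs{z_{F_{k_m}}}<2\sigma$ and $\abs\theta>3\sigma$.
  By~\eqref{eq:cesaro} the $\abs\nu$-measure of this set tends to zero.
  Therefore
  \[
  \Phi_{h_m}(TD_M)=\int u_mv_m\,d\nu\to\int\psi(\theta)\,d\nu\ ,
  \]
  and~\eqref{eq:psi} gives $\Phi(TD_M)\geq\frac12$.

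  We turn to~(ii). If $S\in\cD$, then
  $\abs{\Phi_{h_m}(S)}\leq\sigma^{-1}\int\abs{\zeta_m}\,d\abs{\nu_S}$,
  which tends to zero by Lemma~\ref{lem:dp}. Now let $N$ be infinite with
  $M\cap N$ finite. For $m\in M\setminus N$ take $V_m$ from
  Lemma~\ref{lem:absent}, and put $\tilde V_m=V_m\otimes C_\sigma$. The
  function $h_m$ depends on $x$ through $2k_m$ coordinates, and
  \[
  2^{k_m}\norm{D_N-\tilde V_m}_{2\to2}\leq2^{k_m}\vare_{m+1}\leq\frac1m\ .
  \]
  Moreover, $0\leq\tilde V_m\leq2^{k_{m-1}}P_0\otimes C_\sigma$.
  So~\eqref{eq:bonami} yields
  \[
  \norm{\tilde V_m}_{p\to p'}\capa_p(H_m)\leq2^{k_{m-1}}\vare_m=\frac1m\ .
  \]
  By Lemma~\ref{lem:vanish}, $\Phi$ vanishes on $\cJ^{D_N}$.

  For the last assertion, assign to $\cA\subset\cC$ the closed ideal
  generated by $\cD\cup\{TD_M:M\in\cA\}$. It lies between $\cD$ and
  $\cD\vee\cJ$. By~(i) and~(ii), for $M\in\cC$ it contains $TD_M$ if and
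  only if $M\in\cA$.
\end{proof}

\begin{rem}
  A Markov operator describes a pair of correlated random variables, and
  composing it on both sides with Markov operators amounts to processing
  the two variables separately. In information theory the norm on
  functions of mean zero and hypercontractivity are familiar obstructions
  to simulating one pair from another in this way; see
  Witsenhausen~\cite{witsenhausen} and Kamath and Anantharam~\cite{ka}.
  That point of view suggested the two hypotheses of
  Lemma~\ref{lem:vanish}.
\end{rem}

\section{Further examples, remarks and open problems}
\label{sec:further}

The ideals found so far depend on a rapidly increasing sequence of
integers. The same functionals also distinguish some ideals whose
definitions involve no choices. For $2\leq q<\infty$, let $\cG_q$ be the
closed ideal generated by $\cG$ and all Markov operators whose
restriction to $L_2$ belongs to the Schatten class $S_q$. As in
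Lemma~\ref{lem:absent}, compactness on $L_2$ gives $\cG_q\subset\cD$.
Since Hilbert--Schmidt operators have kernels, $\cG_2=\cG$ by~(c). All
the classes $S_q$ have the same closure in $\cL(L_2)$, but closure in
$\cL(L_1)$ keeps them apart.

\begin{thm}
  \label{thm:chains}
  \mbox{}
  \begin{itemize}
  \item[(i)] If $2\leq q<s<\infty$, then $\cG_q\subsetneq\cG_s$.
  \item[(ii)] If $0<\sigma<\rho\leq1$, then
    $\cD\vee\cJ^{C_\sigma}\subsetneq\cD\vee\cJ^{C_\rho}$.
  \end{itemize}
\end{thm}

\begin{proof}
  (i) Fix $\alpha$ with $2/s<\alpha<2/q$, and put
  $d_k=\lceil2^{\alpha k}\rceil$. Choose $d_k$ points of $\{-1,1\}^k$
  independently and uniformly, and let $\lambda_k$ be their empirical
  distribution. By Hoeffding's inequality, for each non-trivial character
  $\chi$ the estimate
  \[
  \abs{\hat\lambda_k(\chi)}\leq\sqrt{2(k+2)/d_k}
  \]
  fails with probability at most $2e^{-k-2}$. So we can fix the points in
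  such a way that it holds for all non-trivial $\chi$. As $\alpha s>2$,
  it follows that
  $\sum_k\sum_{\chi\neq\one}\abs{\hat\lambda_k(\chi)}^s<\infty$. Write
  $\Omega=\prod_k\{-1,1\}^k$, and let $R$ be convolution by
  $\bigotimes_k\lambda_k$. Then
  $\norm R_{S_s}^s=\prod_k\sum_\chi\abs{\hat\lambda_k(\chi)}^s<\infty$,
  so $R\in\cG_s$.

  Let $f_k$ be the indicator of the support of $\lambda_k$, viewed as a
  function of the $k^{\text{th}}$ block, and put $h_k(x,y)=f_k(xy)$. Then
  $\Phi_{h_k}(R)=1$. We have
  $h_k=\sum_\chi\hat f_k(\chi)\,\chi\otimes\chi$, where the sum has $2^k$
  terms, and
  \[
  \sum_\chi\hat f_k(\chi)^2=\int h_k\,d(\mu\otimes\mu)\leq d_k2^{-k}\to0\ .
  \]
  Hence $\Phi_{h_k}\to0$ pointwise on $\cG$ by~(c). If $S\in\cL(L_1)$
  restricts to an element of $S_q$, then
  $\sum_\chi\abs{\ip{S\chi}\chi}^q\leq\norm S_{S_q}^q$, and H\"older's
  inequality gives
  \[
  \abs{\Phi_{h_k}(S)}\leq(d_k2^{-k})^{1/2}\,2^{k(1/2-1/q)}\norm S_{S_q}
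  =d_k^{1/2}2^{-k/q}\norm S_{S_q}\to0\ .
  \]
  Since $S_q$ is an ideal of $\cL(L_2)$, Lemma~\ref{lem:truncate} now
  shows that $\Phi_{h_k}\to0$ pointwise on $\cG_q$. Thus $R\notin\cG_q$.

  (ii) The inclusion follows from $C_\sigma=C_{\sigma/\rho}C_\rho$. Fix
  $\tau\in(\sigma,\rho)$, and let $h_k$ be the indicator of
  $\{\abs{z_{\{1,\dots,k\}}}\geq\tau\}$. With respect to $\nu_{C_\rho}$
  the products $x_ny_n$ are independent signs of mean $\rho$, so
  $\Phi_{h_k}(C_\rho)\to1$. By Lemma~\ref{lem:dp}, $\Phi_{h_k}\to0$
  pointwise on $\cD$. The same holds on $\cJ^{C_\sigma}$
  by~\eqref{eq:bonami}, Lemma~\ref{lem:capacity}, and
  Lemma~\ref{lem:vanish} with $V_k=D=C_\sigma$. Hence
  $C_\rho\notin\cD\vee\cJ^{C_\sigma}$.
\end{proof}

\begin{rem}
  Let $X$ be a Banach space with a complemented copy of $L_1$. For a
  closed ideal $\cJ$ of $\cL(L_1)$, consider the operators $S\in\cL(X)$
  such that $ASB\in\cJ$ for all $A\colon X\to L_1$ and
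  $B\colon L_1\to X$. They form a closed ideal of $\cL(X)$, which
  contains $T\oplus0$ exactly when $T\in\cJ$. So $\cL(X)$ has at least
  $2^\fc$ large closed ideals as well.
\end{rem}

Theorems~\ref{main:G} and~\ref{main:D} show that $\cG$ and $\cD$ have no
immediate successors. We do not know whether this is true of every large
closed ideal below $\cM$.

\begin{problem}
  Let $\cG\subset\cI\subsetneq\cJ\subset\cM$ be closed ideals of
  $\cL(L_1)$. Is there a closed ideal strictly between $\cI$ and $\cJ$?
  Are there $2^\fc$ of them?
\end{problem}

Our proofs use the order structure of $\cL(L_1)$ throughout. This leads
to the following question.

\begin{problem}
  Does every large closed ideal of $\cL(L_1)$ contain the modulus of each
  of its elements?
\end{problem}

\end{document}
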